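\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title{Multifractal analysis of harmonic functions on Sierpi\'nski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $h$ be a harmonic function for the Brownian motion on a generalized Sierpi\'nski carpet. We prove that its scaling function $\zeta(q)$ exists for all $q>0$. Whenever $\beta$ is a one-sided derivative of $\zeta$, the points where $h$ has H\"older exponent $\beta$ form a set of Hausdorff dimension $\zeta^*(\beta)$, the Legendre transform of $\zeta$. The same holds for the energy measure of $h$. From rescaled copies of $h$ we obtain a harmonic function for which the formula holds on the whole interval $[\zeta'(+\infty),\zeta'(0+)]$. On the standard carpet this interval contains $[\log_3(26/9),1]$, and every non-constant harmonic function has more than one finite H\"older exponent.
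\end{abstract}

\maketitle

\section{Introduction}\label{S1}

Let $d\ge2$, $L\ge3$ and $D\subsetneq\{0,\ldots,L-1\}^d$. Put $F_i(x)=(x+i)/L$ for $i\in D$, and let $K$ be the attractor of these maps. We assume that $K$ is a \emph{generalized Sierpi\'nski carpet} (see Sect.~\ref{S31}). Examples are the Menger sponge and the \emph{standard carpet}, for which $d=2$, $L=3$ and $D=\{0,1,2\}^2\setminus\{(1,1)\}$. Such a set carries a canonical diffusion, its Brownian motion \cite{BB89,BB99,BBKT}, and hence a canonical notion of harmonic function.

Harmonic functions on $K$ are H\"older continuous, by the Harnack inequality of Barlow and Bass. The question is how their regularity varies from point to point, and whether this variation obeys the multifractal formalism. On the Sierpi\'nski gasket the harmonic functions on a cell form a finite-dimensional space, so this is a question about products of matrices. Carpets are infinitely ramified and admit no such reduction. In this paper we answer the question for carpets, in the range of positive moments.

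We first fix some notation. For $w=w_1\cdots w_n\in D^n$ write $|w|=n$ and $F_w=F_{w_1}\circ\cdots\circ F_{w_n}$, and call $K_w=F_w(K)$ a \emph{cell of level $n$}. Let $N(w)$ be the union of the cells of level $n$ which meet $K_w$. Balls $B(x,r)$ are open and relative to $K$, and $\osc(h;A)=\sup_Ah-\inf_Ah$. Throughout the paper:
\begin{equation}\label{e-h}
\text{$h$ is harmonic in an open set $U\supset N(v)$ and is not constant on $K_v$.}
\end{equation}
Any harmonic function which is not locally constant satisfies \eqref{e-h} for some word $v$. The \emph{H\"older exponent} of $h$ at $x$ is
$$
\beta_h(x)=\lim_{r\to0}\frac{\log\osc(h;B(x,r))}{\log r},
$$
if the limit exists. Its \emph{level sets} are $E_h(\beta)=\{x\in K_v:\beta_h(x)=\beta\}$. The \emph{scaling function} of $h$ on $K_v$ is
\begin{equation}\label{e-zeta}
\zeta_h(q)=\lim_{n\to\infty}-\frac1n\log_L\sum_{w\in D^n}\osc(h;N(vw))^q,\qquad q>0.
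\end{equation}
Write $\zeta_h'(+\infty)=\lim_{q\to+\infty}\zeta_h(q)/q$. The multifractal formalism of Frisch and Parisi \cite{FP} predicts that
\begin{equation}\label{e-mf}
E_h(\beta)\ne\emptyset\quad\text{and}\quad\dim_HE_h(\beta)=\zeta_h^*(\beta):=\inf_{q>0}\{\beta q-\zeta_h(q)\}.
\end{equation}

Our main result applies to all carpets, in all dimensions.

\begin{thm}\label{thm-1}
Let $h$ satisfy \eqref{e-h}. Then
\begin{itemize}
\item[(i)] The limit \eqref{e-zeta} exists and is finite for every $q>0$.
\item[(ii)] \eqref{e-mf} holds for $\beta=\zeta_h'(q+)$ and $\beta=\zeta_h'(q-)$, for every $q>0$. It also holds for $\beta=\zeta_h'(+\infty)$.
\end{itemize}
In particular, $\zeta_h(q)=\min\{\beta q-\dim_HE_h(\beta):E_h(\beta)\neq\emptyset\}$ for all $q>0$.
\end{thm}

If $\zeta_h'$ has a jump, Theorem \ref{thm-1} does not cover the exponents strictly inside it. We have not been able to treat these exponents for every $h$. We can treat them for suitable functions built from $h$, with no assumption of differentiability.

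\begin{thm}\label{thm-2}
Let $h$ satisfy \eqref{e-h}. Then there is a function $g$, satisfying \eqref{e-h} for some word $v'$, with the following properties.
\begin{itemize}
\item[(i)] On $K$, the function $g\circ F_{v'}$ is a uniform limit of linear combinations of constants and of the functions $h\circ F_{vw}$.
\item[(ii)] \eqref{e-mf} holds for $g$ at every finite $\beta\in[\zeta_g'(+\infty),\zeta_g'(0+)]$.
\end{itemize}
\end{thm}

On the standard carpet these spectra are never trivial.

\begin{thm}\label{thm-3}
Let $K$ be the standard carpet and let $h$ satisfy \eqref{e-h}. Then
$$
\zeta_h'(+\infty)\le\log_3(26/9)<1\le\zeta_h'(1+).
$$
Hence $h$ has points with exponent less than $1$, and points with finite exponent at least $1$. The function $g$ of Theorem \ref{thm-2} satisfies \eqref{e-mf} for all $\beta\in[\log_3(26/9),1]$.
\end{thm}

Theorems \ref{thm-1} and \ref{thm-2} are equivalent to statements about the local dimensions and the $L^q$ spectra of energy measures (Corollary \ref{cor}). They remain true if the limit defining $\beta_h(x)$ is replaced by a lower limit.

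We briefly review earlier work. Kusuoka \cite{Ku} described the energy measures on gaskets by products of matrices and proved that they are singular. Finer properties of these measures were obtained in \cite{BHS,HIN}. The multifractal theory of products of general matrices is due to Feng \cite{Fe09}. For carpets, Hino \cite{Hi05} proved the singularity of energy measures, and Kajino and Murugan \cite{KM} extended it to general sub-Gaussian diffusions. Hino \cite{Hi13} also used compactness of blow-ups of harmonic functions to bound the martingale dimension. The optimal uniform H\"older exponent is discussed in \cite{A}. To our knowledge, neither the existence of \eqref{e-zeta} nor the formula \eqref{e-mf} was known on any generalized Sierpi\'nski carpet.

Here is the outline of the proof. Restricting a harmonic function from $N(w)$ to $N(wi)$ defines a compact operator, and the oscillations in \eqref{e-zeta} are norms of products of these operators applied to $h$. Two things can go wrong when one zooms in repeatedly. First, a rescaled piece of $h$ may lie in an invariant subspace with a different scaling function. We remove such pieces by passing to a quotient. Second, the normalized pieces need not stay in a compact set. We prevent this by keeping only pieces with a bounded doubling ratio. For the counting of these pieces, and for joining them into a Cantor set, we use operator versions of the local box-counting principle and the Moran construction of \cite{Fe12}. No unique continuation property is needed.

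Sect.~\ref{S2} contains the argument for products of compact operators. We apply it in Sect.~\ref{S3} to prove Theorems \ref{thm-1} and \ref{thm-2}. Theorem \ref{thm-3} is proved in Sect.~\ref{S4}, and energy measures are treated in Sect.~\ref{S5}.

\section{A multifractal scheme for products of compact operators}\label{S2}

Put $M=\#D$ and $d_f=\log_LM$. For a word $w$, let $w|k$ be its prefix of length $k$, and let $[w]\subset D^\N$ be its cylinder.

\begin{de}
A \emph{system} $X$ consists of a finite set $T$ of types, a map $T\times D\to T$ written $(t,i)\mapsto ti$, Banach spaces $X_t$ for $t\in T$, and compact linear maps $B_i:X_t\to X_{ti}$ of norm at most $1$. A \emph{vector} of $X$ is an element of one of the spaces $X_t$. A \emph{subsystem} $Y$ is a family of closed subspaces $Y_t\subset X_t$ with $B_iY_t\subset Y_{ti}$.
\end{de}

A subsystem $Y$ and the quotient $X/Y$ are again systems. Write $B_w=B_{w_n}\cdots B_{w_1}$, and let $\|B_w\|_X$ be the maximum over $t$ of the norm of $B_w$ on $X_t$. For a vector $u$, let $\gen u$ be the smallest subsystem containing $u$. Its space of type $t$ is the closed span of those vectors $B_wu$ which have type $t$. For $q>0$ put
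$$
Z_n^X(q)=\sum_{w\in D^n}\|B_w\|_X^q,\qquad Z_n(u,q)=\sum_{w\in D^n}\|B_wu\|^q.
$$
By submultiplicativity the limit
$$
\zeta_X(q)=\lim_{n\to\infty}-\frac1n\log_LZ_n^X(q)\in(-\infty,+\infty]
$$
exists, and $Z^X_n(q)\ge L^{-n\zeta_X(q)}$ for all $n\geq1$. The function $\zeta_X$ is concave, and $\zeta_X(q)/q$ is non-decreasing. So if $\zeta_X$ is finite, then
\begin{equation}\label{e-lin}
\zeta_X(q)\le q\,\zeta_X'(+\infty)<\infty,\qquad q>0.
\end{equation}

The aim of this section is the following theorem.

\begin{thm}\label{thm-op}
Let $X=\gen{u_0}$, and suppose that $\zeta=\zeta_X$ is finite. Assume one of the following.
\begin{itemize}
\item[(a)] $\beta=\zeta'(+\infty)$, or $\beta=\zeta'(q\pm)$ for some $q>0$.
\item[(b)] $\beta\in[\zeta'(+\infty),\zeta'(0+)]$ is finite, and there is a subsystem $Y\ne X$ such that $\zeta_{X/Y}=\zeta$ and every non-zero vector of $X/Y$ generates $X/Y$.
\end{itemize}
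Then there are a probability measure $m$ on $D^\N$ and numbers $\eta_n\to0$ such that
\begin{equation}\label{e-m}
m[w]\le L^{-n(\zeta^*(\beta)-\eta_n)}\quad\text{and}\quad\|B_wu_0\|\ge L^{-n(\beta+\eta_n)}
\end{equation}
for all $w\in D^n$ with $m[w]>0$.
\end{thm}

We start with three lemmas on scaling functions. Analogues of the first are known for matrices \cite{FK} and for the joint spectral radius \cite{ST}.

\begin{lem}\label{lem-min}
For every subsystem $Y$ we have $\zeta_X=\min\{\zeta_Y,\zeta_{X/Y}\}$.
\end{lem}

\begin{proof}
The inequality ``$\le$'' is clear. For the other one, let $w,w'\in D^n$, let $u$ be a unit vector and let $\theta>0$. Write $B_wu=y+z$ with $y\in Y$ and $\|z\|\le\|B_w\|_{X/Y}+\theta$. Then $\|y\|\le2\|B_w\|_X+\theta$. Applying $B_{w'}$ and letting $\theta\to0$ gives
$$
\|B_{ww'}\|_X\le2\|B_w\|_X\|B_{w'}\|_Y+\|B_w\|_{X/Y}\|B_{w'}\|_X.
$$
Thus $Z_{2n}^X\le4^qZ_n^X\,(Z_n^Y+Z_n^{X/Y})$. Hence $2\zeta_X\ge\zeta_X+\min\{\zeta_Y,\zeta_{X/Y}\}$, which proves the lemma when $\zeta_X(q)<\infty$. The remaining case is trivial.
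\end{proof}

\begin{lem}\label{lem-vec}
For every vector $u$ and every $q>0$,
$$
\lim_{n\to\infty}-\frac1n\log_LZ_n(u,q)=\zeta_{\gen u}(q).
$$
\end{lem}

\begin{proof}
We may take $X=\gen u$. Write $Z_n=Z_n^X(q)$, $Z_n(u)=Z_n(u,q)$ and $\zeta=\zeta_X(q)$. Since $Z_n(u)\le\|u\|^qZ_n$, we may assume $\zeta<\infty$, and only a lower bound for $Z_n(u)$ is needed. Note that
\begin{equation}\label{e-step}
Z_{n+1}(u)\le MZ_n(u).
\end{equation}

Choose $\theta>0$ with $2^qM\theta^q\le L^{-\zeta}/4$. By compactness, the images of the unit balls under the maps $B_i$ lie within distance $\theta$ of a finite set $\mathcal N$ of vectors. We may take each element of $\mathcal N$ to be a finite linear combination of vectors $B_{w'}u$. Then
$$
\|B_{iw}\|_X\le\max_{y\in\mathcal N}\|B_wy\|+\theta\|B_w\|_X.
$$
We have $Z_n(B_{w'}u)\le Z_{n+|w'|}(u)\le M^{|w'|}Z_n(u)$. Raising the last display to the power $q$ and summing, we get
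\begin{equation}\label{e-rank}
Z_{n+1}\le CZ_n(u)+\tfrac14L^{-\zeta}Z_n,
\end{equation}
with $C$ independent of $n$.

Given $n$, let $n'\ge n$ be the first index with $Z_{n'+1}\ge\frac12L^{-\zeta}Z_{n'}$. For $n\le k\le n'$,
$$
1\le L^{k\zeta}Z_k\le2^{-(k-n)}L^{n\zeta}Z_n=2^{-(k-n)}L^{o(n)}.
$$
So $n'$ exists and $n'=n+o(n)$. By \eqref{e-rank}, $CZ_{n'}(u)\ge\frac14L^{-(n'+1)\zeta}$. By \eqref{e-step}, $Z_n(u)\ge M^{n-n'}Z_{n'}(u)\ge L^{-n\zeta-o(n)}$.
\end{proof}

\begin{lem}\label{lem-quot}
Suppose that $\zeta=\zeta_X$ is finite, and let $(q_k)$ be a sequence with $\inf_kq_k>0$. Then there is a subsystem $Y\ne X$ such that each non-zero vector $u$ of $X/Y$ satisfies $\zeta_{\gen u}(q_k)=\zeta(q_k)$ for infinitely many $k$.
\end{lem}

\begin{proof}
Let $\mathcal Y$ be the family of subsystems $Y$ such that $\zeta_{X/Y}(q_k)=\zeta(q_k)$ for infinitely many $k$. It contains $0$ and does not contain $X$.

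Let $(Y^a)$ be a chain in $\mathcal Y$, and let $Y$ be the closure of its union. The maps $B_i$ send the unit balls of $Y$ to relatively compact subsets of $Y$. So $\theta_a:=\max_i\|B_i\|_{Y/Y^a}$ is arbitrarily small for suitable $a$. Since $\zeta_{Y/Y^a}(q)\ge-d_f+q\log_L(1/\theta_a)$, we can by \eqref{e-lin} choose $a$ such that $\zeta_{Y/Y^a}(q_k)>\zeta(q_k)$ for all $k$. Lemma \ref{lem-min} gives $\zeta_{X/Y^a}=\min\{\zeta_{Y/Y^a},\zeta_{X/Y}\}$, and therefore $Y\in\mathcal Y$.

By Zorn's lemma, $\mathcal Y$ has a maximal element $Y$. If $u\neq0$ is a vector of $X/Y$, then $\gen u=Y'/Y$ for a subsystem $Y'\supsetneq Y$. By maximality, $\zeta_{X/Y'}(q_k)>\zeta(q_k)$ for all large $k$. The conclusion follows from $\zeta_{X/Y}=\min\{\zeta_{\gen u},\zeta_{X/Y'}\}$.
\end{proof}

\begin{de}
A vector $u$ \emph{attains} the pair $(\beta,s)\in[0,\infty)\times\R$ if, for every $\epsilon>0$ and all large $n$,
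$$
\#\{w\in D^n:\|B_wu\|>L^{-n(\beta+\epsilon)}\}\ge L^{n(s-\epsilon)}.
$$
A pair is \emph{good} for a system if every non-zero vector attains it.
\end{de}

The set of pairs attained by $u$ is closed. If it contains $(\beta,s)$, then it contains $(\beta,s')$ for all $s'\le s$.

\begin{lem}\label{lem-cheb}
Let $\zeta$ be a finite concave function on $(0,\infty)$, differentiable at $q$, with $\beta=\zeta'(q)\ge0$. If $\zeta_{\gen u}\ge\zeta$, with equality at $q$, then $u$ attains $(\beta,\beta q-\zeta(q))$.
\end{lem}

\begin{proof}
Given $\epsilon>0$, choose $\theta\in(0,q)$ with
$$
\zeta(q-\theta)+\theta(\beta+\epsilon)>\zeta(q),\qquad\zeta(q+\theta)-\theta(\beta-\epsilon)>\zeta(q).
$$
The words with $\|B_wu\|\le L^{-n(\beta+\epsilon)}$ contribute at most $L^{-n\theta(\beta+\epsilon)}Z_n(u,q-\theta)$ to $Z_n(u,q)$. The words with $\|B_wu\|\ge L^{-n(\beta-\epsilon)}$ contribute at most $L^{n\theta(\beta-\epsilon)}Z_n(u,q+\theta)$. By Lemma \ref{lem-vec}, both bounds are exponentially smaller than $Z_n(u,q)=L^{-n\zeta(q)+o(n)}$. Each remaining word contributes at most $L^{-nq(\beta-\epsilon)}$. So at least $L^{n(q(\beta-\epsilon)-\zeta(q))-o(n)}$ words remain. As $\epsilon$ is arbitrary, the lemma follows.
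\end{proof}

For $\delta>0$, let $\mathcal K_\delta$ be the set of unit vectors in the closure of $\{B_iy:i\in D,\ \|y\|\le1/\delta\}$. This set is compact, and it increases as $\delta$ decreases. In the next lemma it is essential that $\delta$ does not depend on $\mathcal K$.

\begin{lem}[Local box counting]\label{lem-box}
Let $(\beta,s)$ be good and let $\epsilon>0$. Then there is $\delta>0$ with the following property. For every compact set $\mathcal K$ of unit vectors there is $N$ such that, for each $u\in\mathcal K$, one can find $1\le k\le N$ and $G\subset D^k$ with $\#G\ge L^{k(s-\epsilon)}$ and
$$
\|B_wu\|>L^{-k(\beta+\epsilon)},\qquad B_wu/\|B_wu\|\in\mathcal K_\delta\qquad(w\in G).
$$
\end{lem}

\begin{proof}
Choose $\theta\in(0,1/2)$ with $(1+d_f)\theta<\epsilon$ and $(\beta+\theta)/(1-\theta)<\beta+\epsilon$. Put $\delta=L^{-(\beta+1)/\theta}$.

Fix a unit vector $u$ and a large $n$. There are at least $L^{n(s-\theta)}$ words $w\in D^n$ with $\|B_wu\|>L^{-n(\beta+\theta)}$. For such a word, let $k$ be the smallest index in $\{0,\ldots,n\}$ which maximizes $\delta^{-k}\|B_{w|k}u\|$. Then $\delta^{-k}\ge\delta^{-n}L^{-n(\beta+\theta)}$, so $k\ge(1-\theta)n$. The choice of $k$ and the bound $\|B_{w|k}u\|\ge\|B_wu\|$ give
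\begin{equation}\label{e-open}
\|B_{w|k}u\|>\delta\|B_{w|k-1}u\|,\qquad\|B_{w|k}u\|>L^{-k(\beta+\epsilon)}.
\end{equation}
Take the most frequent value of $k$, and let $G$ be the set of the corresponding prefixes $w|k$. Each prefix has at most $M^{\theta n}$ extensions to length $n$. Hence, for large $n$,
$$
\#G\ge\max\Big\{1,\frac{L^{n(s-\theta)}}{(n+1)M^{\theta n}}\Big\}\ge L^{k(s-\epsilon)}.
$$
The first inequality in \eqref{e-open} shows that $B_{w|k}u/\|B_{w|k}u\|\in\mathcal K_\delta$. The finitely many strict inequalities \eqref{e-open} persist in a neighbourhood of $u$, with the same $k$ and $G$. Finitely many such neighbourhoods cover $\mathcal K$.
\end{proof}

\begin{pro}\label{pro-moran}
Let $(\beta,s)=p(\beta_1,s_1)+(1-p)(\beta_2,s_2)$, where $p\in[0,1]$ and both pairs $(\beta_1,s_1)$, $(\beta_2,s_2)$ are good. Then for every $u\ne0$ there are a probability measure $m$ on $D^\N$ and numbers $\eta_n\to0$ such that $m[w]\le L^{-n(s-\eta_n)}$ and $\|B_wu\|\ge L^{-n(\beta+\eta_n)}$ whenever $w\in D^n$ and $m[w]>0$.
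\end{pro}

\begin{proof}
Assume $\|u\|=1$. For $j\ge1$, let $\delta_j$ be a value of $\delta$ in Lemma \ref{lem-box} which works for both pairs with $\epsilon=1/j$. Let $N_j$ be a corresponding bound for the compact set
$$
\mathcal C_j=\{u\}\cup\mathcal K_{\delta_1}\cup\cdots\cup\mathcal K_{\delta_j}.
$$
We take $(N_j)$ non-decreasing. Choose integers $0=n_1<n_2<\cdots$ with $n_j\ge jN_j$ for $j\ge2$.

We build a tree of words, starting from the empty word. Each node is a concatenation of blocks of kind $1$ or $2$. Suppose that $w$ is a node of length $n\in[n_j,n_{j+1})$ and that $u_w=B_wu/\|B_wu\|\in\mathcal C_j$. Let $a$ be the total length of its blocks of kind $1$. Set $\iota=1$ if $a\le pn$, and $\iota=2$ otherwise. Apply Lemma \ref{lem-box} to $u_w$ and $(\beta_\iota,s_\iota)$ with $\epsilon=1/j$, obtaining a set $G$. The children of $w$ are the words $ww'$ with $w'\in G$, and their last block has kind $\iota$. Divide the mass of $w$ equally among them. Since $u_{ww'}\in\mathcal K_{\delta_j}$, the construction continues, and it defines $m$.

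By induction, $|a-pn|\le N_j$ at each node of length $n\in[n_j,n_{j+1})$, and $N_j\le n/j$ for $j\ge2$. Multiplying the estimates of Lemma \ref{lem-box} along a branch, we obtain, uniformly over the nodes $w$ of length $n$,
\begin{align*}
-\log_L\|B_wu\|&\le a\beta_1+(n-a)\beta_2+o(n)=n\beta+o(n),\\
-\log_Lm[w]&\ge as_1+(n-a)s_2-o(n)=ns-o(n).
\end{align*}
Consecutive nodes differ in length by $o(n)$, and both $\|B_wu\|$ and $m[w]$ are non-increasing along a branch. So the same estimates hold for all words of positive mass.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-op}]
At a point $q$ where $\zeta$ is differentiable, put
$$
P(q)=\big(\zeta'(q),\,q\zeta'(q)-\zeta(q)\big)=\big(\zeta'(q),\zeta^*(\zeta'(q))\big).
$$
If such points $q_k$ tend to $q>0$ from the right or from the left, then $P(q_k)\to(\beta,\zeta^*(\beta))$, where $\beta=\zeta'(q+)$ or $\zeta'(q-)$ respectively. If $q_k\to+\infty$, then $\zeta'(q_k)\to\beta=\zeta'(+\infty)$ and $\zeta^*(\zeta'(q_k))\ge\zeta^*(\beta)$. If $q_k\to0$ and $\beta=\zeta'(0+)$ is finite, then $P(q_k)\to(\beta,-\zeta(0+))=(\beta,\zeta^*(\beta))$. In each case, a vector which attains infinitely many of the pairs $P(q_k)$ also attains $(\beta,\zeta^*(\beta))$.

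In case (a), choose such a sequence $(q_k)$ for $\beta$, and take $Y$ from Lemma \ref{lem-quot}. Every vector $u$ of $X/Y$ satisfies $\zeta_{\gen u}\ge\zeta$. So by Lemma \ref{lem-cheb}, the pair $(\beta,\zeta^*(\beta))$ is good for $X/Y$.

In case (b), every $P(q)$ is good for $X/Y$ by Lemma \ref{lem-cheb}. Hence $(\beta,\zeta^*(\beta))$ is good when $\beta$ is a one-sided derivative or an endpoint of the interval. Any other $\beta$ lies in an interval $[\zeta'(q+),\zeta'(q-)]$, on which $\zeta^*$ is affine. Then $(\beta,\zeta^*(\beta))$ is a convex combination of two good pairs.

In both cases the image of $u_0$ in $X/Y$ is non-zero, because $u_0$ generates $X$ and $Y\ne X$. Apply Proposition \ref{pro-moran} to this image. Quotient norms do not exceed the original norms, so \eqref{e-m} follows.
\end{proof}

\section{Harmonic functions on generalized carpets}\label{S3}

\subsection{The Dirichlet form and local estimates}\label{S31}

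Let $Q_1=\bigcup_{i\in D}F_i([0,1]^d)$. The set $K$ is a generalized Sierpi\'nski carpet if the following conditions hold \cite{BBKT,Ka}.
\begin{itemize}
\item $Q_1$ is connected, and is invariant under the symmetries of $[0,1]^d$.
\item $Q_1$ contains the edge $[0,1]\times\{0\}^{d-1}$.
\item For every box which is a union of cubes of the grid $L^{-1}\mathbb Z^d$ and has all sides of length $1/L$ or $2/L$, its intersection with $Q_1$ has empty or connected interior.
\end{itemize}
Then $K$ is connected and contains all edges of the unit cube. In particular, two cells of the same level which meet share a vertex. Consequently, for $u$ continuous,
\begin{equation}\label{e-chain}
\osc(u;K_w)\le M\max_{i\in D}\osc(u;K_{wi}),\qquad
\osc(u;N(w))\le3\max_{\substack{|w'|=|w|\\K_{w'}\subset N(w)}}\osc(u;K_{w'}).
\end{equation}

Let $\mu$ be the normalized $d_f$-dimensional Hausdorff measure on $K$. Brownian motion is associated with a strongly local regular Dirichlet form $(\E,\F)$ on $L^2(\mu)$, invariant under the symmetries of the cube. Write $\E(u)=\E(u,u)$. There is $\rho>0$ such that
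\begin{equation}\label{e-ss}
\begin{gathered}
\F\cap C(K)=\{u\in C(K):u\circ F_i\in\F\text{ for all }i\in D\},\\
\E(u)=\rho\sum_{i\in D}\E(u\circ F_i);
\end{gathered}
\end{equation}
see \cite[Sect.~2]{Ka}. Put $d_w=d_f+\log_L\rho$. The energy measure $\Gamma_u$ is defined, for bounded $u\in\F$, by $\int\varphi\,d\Gamma_u=\E(u,u\varphi)-\frac12\E(u^2,\varphi)$ for $\varphi\in\F\cap C(K)$. By \eqref{e-ss}, $\Gamma_u=\rho^n\sum_{|w|=n}(F_w)_*\Gamma_{u\circ F_w}$.

A continuous function $h$ on an open set $U\subset K$ is \emph{harmonic} if each point of $U$ has a neighbourhood on which $h$ agrees with some $f\in\F\cap C(K)$, where $\E(f,\varphi)=0$ for all $\varphi\in\F\cap C(K)$ supported in that neighbourhood. By locality, $\Gamma_h$ is well defined on $U$.

The form satisfies sub-Gaussian heat kernel estimates with walk dimension $d_w$ \cite{BB99,BBKT}. We use three standard consequences, all for small $r$. The elliptic Harnack inequality \cite{BB99,BBKT} gives $\kappa>0$ such that, for $h$ harmonic in $B(x,r)$,
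\begin{equation}\label{e-hol}
\osc(h;B(x,s))\le C(s/r)^\kappa\osc(h;B(x,r)),\qquad s\le r.
\end{equation}
The Poincar\'e inequality \cite[Theorem 2.8]{KM} says that, for some $A_0\ge1$ and all $f\in\F$,
$$
\inf_{c\in\R}\int_{B(x,r)}|f-c|^2\,d\mu\le Cr^{d_w}\,\Gamma_f(B(x,A_0r)).
$$
The reverse Poincar\'e inequality \cite[Sect.~3]{KM} implies that, for $h$ harmonic in $B(x,2r)$,
\begin{equation}\label{e-up}
\Gamma_h(B(x,r))\le Cr^{d_f-d_w}\osc(h;B(x,2r))^2.
\end{equation}

There is also a converse to \eqref{e-up}. With $A=3A_0$, for $h$ harmonic in $B(x,Ar)$,
\begin{equation}\label{e-low}
r^{d_f-d_w}\osc(h;B(x,r))^2\le C\,\Gamma_h(B(x,Ar)).
\end{equation}
To see this, let $c$ be the mean of $h$ on $B(x,2r)$, let $I^2$ be the mean of $|h-c|^2$ on this ball, and put $S(s)=\sup_{B(x,s)}|h-c|$. Let $r\le s<s'\le2r$ and $y\in B(x,s)$. Compare $h(y)$ with the mean of $h$ on $B(y,\theta(s'-s))$, where $\theta$ is a small constant. By \eqref{e-hol},
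$$
S(s)\le\tfrac12S(s')+C\big(r/(s'-s)\big)^{d_f/2}I.
$$
The usual iteration gives $S(r)\le CI$, and the Poincar\'e inequality yields \eqref{e-low}.

\subsection{The restriction operators}

The \emph{type} of a word $w\in D^n$ is
$$
t(w)=\{k\in\{-1,0,1\}^d:K_w+L^{-n}k\text{ is a cell of level }n\}.
$$
Let $T$ be the finite set of types which occur. The type $t(wi)$ depends only on $t(w)$ and $i$, which defines the map $(t,i)\mapsto ti$. Put $K^t=\bigcup_{k\in t}(K+k)$, so that $N(w)=F_w(K^{t(w)})$. Put also $O(w)=K\cap F_w((-1,2)^d)$. This is an open subset of $K$ contained in $N(w)$. For $x\in K_w$ and $n=|w|$,
\begin{equation}\label{e-ball}
B(x,L^{-n})\subset N(w)\subset B(x,3\sqrt d\,L^{-n}).
\end{equation}

Let $H_t$ be the space of functions $u\in C(K^t)$, modulo constants, such that $u\circ F_w^{-1}$ is harmonic in $O(w)$ for a word $w$ of type $t$. We give it the norm $\osc(u;K^t)$. Define $B_i:H_t\to H_{ti}$ by $B_iu=(u\circ F_i)|_{K^{ti}}$.

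\begin{lem}\label{lem-sys}
The space $H_t$ does not depend on the choice of $w$, and $H=(H_t)_{t\in T}$ is a system.
\end{lem}

\begin{proof}
If $t(w)=t(w')$, then $S=F_{w'}\circ F_w^{-1}$ maps $N(w)$ onto $N(w')$ and $O(w)$ onto $O(w')$, and it sends cells to cells. Let $\varphi\in\F\cap C(K)$ be supported in $O(w')$. By \eqref{e-ss}, the function $\varphi\circ S$, extended by zero, belongs to $\F\cap C(K)$, and its energy is $\rho^{|w|-|w'|}\E(\varphi)$. In the definition of harmonicity we may multiply $f$ by a cutoff function. So composition with $S$ preserves harmonicity. This proves the first assertion. Since $O(wi)\subset O(w)$, it also shows that $B_i$ maps $H_t$ into $H_{ti}$. Clearly $\|B_i\|\le1$.

Suppose that harmonic functions $h_n$ converge uniformly on $O(w)$. Let $\chi\in\F\cap C(K)$ be a cutoff function supported in a small ball of $O(w)$. By \eqref{e-up} applied to $h_n-h_{n'}$, the sequence $(\chi h_n)$ is Cauchy in $\F$. So the limit is harmonic, and $H_t$ is complete. Finally, $N(wi)$ is a compact subset of $O(w)$. By \eqref{e-hol} and the Arzel\`a--Ascoli theorem, $B_i$ is compact.
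\end{proof}

Let $h$ satisfy \eqref{e-h}, and put $u_0=h\circ F_v\in H_{t(v)}$. Then
$$
\|B_wu_0\|=\osc(h;N(vw)).
$$
By Lemma \ref{lem-vec}, the limit \eqref{e-zeta} exists and $\zeta_h=\zeta_{\gen{u_0}}$. By \eqref{e-chain}, $\max_{|w|=n}\|B_wu_0\|\ge M^{-n}\osc(h;K_v)$, so $\zeta_h$ is finite. This proves Theorem \ref{thm-1}(i).

\begin{pro}\label{pro-dim}
Let $\beta\in[\zeta_h'(+\infty),\zeta_h'(0+)]$ be finite. If there is a measure $m$ satisfying \eqref{e-m} with $\zeta=\zeta_h$, then \eqref{e-mf} holds.
\end{pro}

\begin{proof}
Let $A(\gamma)$ be the set of $x\in K_v$ at which the lower limit in the definition of $\beta_h(x)$ is at most $\gamma$. Fix $q,\epsilon>0$. By \eqref{e-ball}, each $x\in A(\gamma)$ lies, for infinitely many $n$, in a cell $K_{vw}$ with $|w|=n$ and $\|B_wu_0\|\ge L^{-n(\gamma+\epsilon)}$. For large $n$ there are at most $L^{n(q(\gamma+\epsilon)-\zeta(q)+\epsilon)}$ such cells. Therefore
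\begin{equation}\label{e-ub}
\dim_HA(\gamma)\le\zeta^*(\gamma)\ \text{ if }\zeta^*(\gamma)\ge0,\qquad A(\gamma)=\emptyset\ \text{ if }\zeta^*(\gamma)<0.
\end{equation}
Put $s=\zeta^*(\beta)$. By \eqref{e-lin}, $s\ge0$. Since $E_h(\beta)\subset A(\beta)$, we get $\dim_HE_h(\beta)\le s$.

We claim that $\zeta^*(\gamma)<s$ for $\gamma<\beta$. If $\gamma<\zeta'(+\infty)$, then $\zeta^*(\gamma)=-\infty$. Otherwise pick $\gamma'\in(\gamma,\beta)$. Then $\gamma'\in[\zeta'(q+),\zeta'(q-)]$ for some $q>0$, and
$$
\zeta^*(\gamma)\le\gamma q-\zeta(q)<\gamma'q-\zeta(q)=\zeta^*(\gamma')\le s.
$$

Let $\nu$ be the image of $m$ under the coding map $\omega\mapsto\bigcap_nK_{v(\omega|n)}$. A ball of radius $L^{-n}$ meets at most $4^d$ cells of level $n$. So \eqref{e-m} gives $\nu(B(x,r))\le r^{s-o(1)}$ uniformly in $x$. Hence $\nu$ vanishes on sets of dimension less than $s$. By \eqref{e-ub} and the claim, $\nu(A(\gamma))=0$ for every $\gamma<\beta$. On the other hand, by \eqref{e-m} and \eqref{e-ball}, the upper limit in the definition of $\beta_h(x)$ is at most $\beta$ for $\nu$-almost every $x$. Thus $\nu(E_h(\beta))=1$. So $E_h(\beta)\neq\emptyset$ and $\dim_HE_h(\beta)\ge s$.
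\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-1}]
Part (i) was proved above. Part (ii) follows from Theorem \ref{thm-op}(a) and Proposition \ref{pro-dim}. For the last assertion, \eqref{e-ub} gives $\zeta_h(q)\le\beta q-\dim_HE_h(\beta)$ whenever $E_h(\beta)\ne\emptyset$. By (ii), equality holds at $\beta=\zeta_h'(q+)$.
\end{proof}

\subsection{Minimal systems}

Let $H^0$ be the subsystem of $H$ formed by the functions which are constant on the central cell $K\subset K^t$. Call a word $w$ \emph{interior} if $K_w\subset(0,1)^d$.

\begin{lem}\label{lem-int}
If $u\in C(K)$ is not constant, then it is not constant on some cell $K_w$ with $w$ interior.
\end{lem}

\begin{proof}
Otherwise $u$ is locally constant on $K\cap(0,1)^d$. The segment $[0,1]\times\{L^{-n}\}^{d-1}$ lies in $K$, and all of it except its endpoints lies in $(0,1)^d$. So $u$ is constant on it. Letting $n\to\infty$ and using symmetry, we see that $u$ is constant on the union of the edges of $[0,1]^d$. The same argument applies to each $u\circ F_w$. Cells which meet share a vertex, and $K$ is connected. So $u$ takes a single value on all vertices of cells. These vertices are dense, a contradiction.
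\end{proof}

\begin{lem}\label{lem-doub}
Let $c=1/(3M^2)$. For every vector $u$ of $H$ outside $H^0$, there are a word $w$ and $i\in D$ with $\osc(u;K_{wi})\ge c\|B_wu\|>0$.
\end{lem}

\begin{proof}
Suppose not. By Lemma \ref{lem-int} and \eqref{e-chain}, there is a word $w^0$ with $\osc(u;K_{w^0})>0$ such that $K_{w^0}$ has distance at least $9L^{-|w^0|}$ from the boundary of $[0,1]^d$.

Suppose that $w^j$ has been chosen with $a:=\osc(u;K_{w^j})>0$. Some child of $K_{w^j}$ has oscillation at least $a/M$. By our assumption, $\|B_{w^j}u\|>a/(cM)=3Ma$. By \eqref{e-chain}, some cell of the same level which meets $K_{w^j}$ has oscillation greater than $Ma$. That cell has a child $K_{w^{j+1}}$ with oscillation greater than $a$.

The total displacement in each coordinate is at most $\sum_{j\geq0}L^{-|w^0|-j}$, so all the cells involved are cells of $K$. We have found cells whose diameters tend to zero and whose oscillations increase. This contradicts the uniform continuity of $u$.
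\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-2}]
Let $\mathcal C$ be the set of vectors $y$ in the closure of $\{B_iy':i\in D,\ \|y'\|\le1\}$ with $\osc(y;K)\ge c$. This set is compact and disjoint from $H^0$. By Lemma \ref{lem-doub}, it meets every subsystem which is not contained in $H^0$. Hence it meets the intersection of any chain of such subsystems. By Zorn's lemma, $\gen{u_0}$ contains a subsystem $X$ which is minimal among those not contained in $H^0$.

Put $Y=X\cap H^0$. By minimality, every vector of $X$ outside $Y$ generates $X$. So every non-zero vector of $X/Y$ generates $X/Y$.

Next we show that $\zeta_{X/Y}=\zeta_X$. Take a vector $u$ of $X$ outside $Y$. By Lemma \ref{lem-int}, there is an interior word $w_0$ such that $u_1=B_{w_0}u$ is also outside $Y$. For every word $w$, the neighbours of $K_{w_0w}$ are cells $K_{w'}$ of $K$. The elements of $Y$ are constant on $K$, so
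$$
\osc(u;K_{w'})=\osc(B_{w'}u;K)\le\|B_{w'}u\|_{X/Y}.
$$
By \eqref{e-chain}, it follows that
$$
Z_n(u_1,q)\le3^{q+d}\sum_{|w'|=n+|w_0|}\|B_{w'}u\|_{X/Y}^q.
$$
Since $\gen{u_1}=X$, Lemma \ref{lem-vec} gives $\zeta_X\ge\zeta_{X/Y}$. The reverse inequality always holds.

Choose a word $v_0$ whose type is that of $u$. Put $g=u\circ F_{v_0}^{-1}$ on $O(v_0)$, and $v'=v_0w_0$. Then $g$ and $v'$ satisfy \eqref{e-h}, and $g\circ F_{v'}=u_1$. Property (i) holds because $u_1\in\gen{u_0}$. Property (ii) follows from Theorem \ref{thm-op}(b), applied to $X=\gen{u_1}$, and Proposition \ref{pro-dim}.
\end{proof}

\section{The proof of Theorem \ref{thm-3}}\label{S4}

In this section $K$ is the standard carpet. Put $u=h\circ F_v$, regarded as an element of $\F\cap C(K)$. Write $o(w)=\osc(h;N(vw))$ and $\zeta=\zeta_h$. The first lemma uses flows, as in the resistance estimates of Barlow and Bass \cite{BB90}.

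\begin{lem}\label{lem-rho}
We have $\log_3\rho\le\zeta(2)\le\log_3(13/9)$.
\end{lem}

\begin{proof}
By \eqref{e-ball}, \eqref{e-low} and bounded overlap, $\sum_{|w|=n}o(w)^2\le C\rho^{-n}$ for large $n$. This is the first inequality.

For $f\in C(K)$, let $a(f)\in\R^4$ be the vector of Lebesgue averages of $f$ over the left, right, bottom and top sides of the unit square. Put
$$
Q(f)=\max\{(j\cdot a(f))^2:j\in\R^4,\ \textstyle\sum_sj_s=0,\ |j|=1\}.
$$
We think of $j$ as a list of outward fluxes. We distribute it among the eight cells of level one, as vectors $j^i\in\R^4$ with zero sum. Each third of the side $s$ receives $j_s/3$, the sides of the hole receive $0$, and a side shared by two cells receives opposite values from them. Any such choice satisfies
\begin{equation}\label{e-flow}
j\cdot a(f)=\sum_{i\in D}j^i\cdot a(f\circ F_i).
\end{equation}

For $j=(-1,1,0,0)$, the flux $1/3$ entering the left middle cell is split equally between its two neighbours. Then a flux $1/2$ crosses each of the top and bottom middle cells, and the right column is symmetric to the left one. This gives
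$$
\sum_i|j^i|^2=2\Big(\frac19+\frac2{36}\Big)+4\Big(\frac19+\frac1{36}+\frac14\Big)+2\cdot\frac12=\frac{26}9=\frac{13}9|j|^2.
$$
For $j=(0,0,-1,1)$ we rotate this picture. For $j=(-1,-1,1,1)$, each middle cell exchanges a flux $1/6$ with each of its two neighbours, and
$$
\sum_i|j^i|^2=4\Big(\frac19+\frac2{36}\Big)+4\Big(\frac29+\frac2{36}\Big)=\frac{16}9=\frac49|j|^2.
$$
These three flows have different parities under the reflections in the two midlines of the square, so they are orthogonal. By linearity, every $j$ with zero sum has a distribution with $\sum_i|j^i|^2\le\frac{13}9|j|^2$. By \eqref{e-flow} and the Cauchy--Schwarz inequality,
$$
Q(f)\le\frac{13}9\sum_{i\in D}Q(f\circ F_i).
$$

There is a word $w_0$ with $Q(u\circ F_{w_0})>0$. Indeed, otherwise the averages of $u$ over the sides of all cells of a given level would coincide, and $u$ would be constant. Since $Q(f)\le4\osc(f;K)^2$, iteration gives $\sum_{|w|=n}o(w_0w)^2\ge c(9/13)^n$ for some $c>0$. This is the second inequality.
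\end{proof}

\begin{lem}\label{lem-cut}
We have $\zeta(1)\le\log_3\rho-1$ and $\zeta'(+\infty)\le\log_3(2\rho)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem-int}, there is an interior word $w_0$ such that $u\circ F_{w_0}$ is not constant. Put $e_0=\rho^{|w_0|}\E(u\circ F_{w_0})>0$.

Consider a closed rectangle in $(0,1)^2$ made of squares of the grid $3^{-n}\mathbb Z^2$. Suppose that its outermost rows and columns surround $K_{w_0}$ and are disjoint from it. Let $R\subset D^n$ be the set of cells in these outermost rows and columns, and call $R$ a \emph{ring}. We claim that, for large $n$,
\begin{equation}\label{e-ring}
\sum_{w\in R}o(w|n-2)\ge c\rho^{-n},
\end{equation}
where $c>0$ is independent of $n$ and $R$.

Fix $\theta\in\F\cap C(K)$ with $0\le\theta\le1$, equal to $0$ on the left side and to $1$ on the right side, and invariant under $x_2\mapsto1-x_2$. Define a function $\chi'$ on $K$ as follows. On the cells in the column through the left edge of the ring, it is a rescaled copy of $\theta$. On the cells in the column through the right edge, it is a rescaled copy of $1-\theta$. It equals $1$ between these columns and $0$ elsewhere. Define $\chi''$ in the same way using rows. These functions are continuous. By \eqref{e-ss}, $\chi=\chi'\chi''\in\F\cap C(K)$. The function $\chi$ equals $1$ on the cells inside the ring and $0$ on the cells outside it. For $w\in R$, the function $\chi\circ F_w$ belongs to a fixed finite list.

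Write $u_w=u\circ F_w$. For large $n=|w|$, \eqref{e-up} and \eqref{e-ball} give $\E(u_w)^{1/2}\le Co(w|n-2)$. In particular these energies are bounded, and so are the energies $\E((\chi u)\circ F_w)$ for $w\in R$. The function $\chi u$ is supported in $(0,1)^2$, where $u$ is harmonic. Hence
$$
0=\E(u,\chi u)=\rho^n\sum_{|w|=n}\E\big(u_w,(\chi u)\circ F_w\big)\ge e_0-C\rho^n\sum_{w\in R}o(w|n-2).
$$
This proves \eqref{e-ring}.

For some $c'>0$ and all large $n$, there are at least $c'3^n$ disjoint rings. Summing \eqref{e-ring} over them gives $\zeta(1)\le\log_3\rho-1$.

Next choose $k$, and a rectangle in $(0,1)^2$ which contains $K_{w_0}$ in its interior and whose sides lie on lines $x_1=(j+\frac12)3^{-k}$ or $x_2=(j+\frac12)3^{-k}$, with $j$ an integer. For $n\ge k$, such a line meets at most $3^k2^{n-k}$ cells of level $n$, because at each level after the $k$th it passes through the central holes. So for large $n$ there is a ring with at most $C2^n$ cells. By \eqref{e-ring}, $\max_{|w|=n-2}o(w)\ge c''(2\rho)^{-n}$. Thus $\zeta(q)\le q\log_3(2\rho)$ for all $q>0$.
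\end{proof}

The exponent $\log_3(2\rho)=d_w-d_f+\log_32$ also appears in \cite{A}, in connection with the uniform H\"older regularity of the heat semigroup.

\begin{proof}[Proof of Theorem \ref{thm-3}]
By Lemma \ref{lem-rho}, $\rho\le13/9$. So Lemma \ref{lem-cut} gives $\zeta'(+\infty)\le\log_3(26/9)<1$. The two lemmas also give $\zeta(2)-\zeta(1)\ge1$. By concavity, $1\le\zeta'(1+)<\infty$. Theorem \ref{thm-1} shows that both $\zeta'(+\infty)$ and $\zeta'(1+)$ occur as exponents. Applying the same bounds to $g$, we see that $[\log_3(26/9),1]\subset[\zeta_g'(+\infty),\zeta_g'(0+)]$. The last assertion now follows from Theorem \ref{thm-2}.
\end{proof}

\section{Local dimensions of energy measures}\label{S5}

Let $K$ again be any generalized Sierpi\'nski carpet, and let $h$ satisfy \eqref{e-h}. The \emph{$L^q$ spectrum} of $\Gamma_h$ on $K_v$ is
$$
\tau_h(q)=\lim_{r\to0}\frac{\log\sup\sum_i\Gamma_h(B(x_i,r))^q}{\log r},\qquad q>0,
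$$
where the supremum is over families of disjoint balls with centres in $K_v$. Let $\widetilde E_h(\alpha)$ be the set of $x\in K_v$ with $\lim_{r\to0}\log\Gamma_h(B(x,r))/\log r=\alpha$.

\begin{cor}\label{cor}
The limit $\tau_h(q)$ exists for all $q>0$. If $\alpha=\tau_h'(+\infty)$, or $\alpha=\tau_h'(q\pm)$ for some $q>0$, then
$$
\widetilde E_h(\alpha)\ne\emptyset\quad\text{and}\quad\dim_H\widetilde E_h(\alpha)=\inf_{q>0}\{\alpha q-\tau_h(q)\}.
$$
For the function $g$ of Theorem \ref{thm-2}, this holds at every finite $\alpha\in[\tau_g'(+\infty),\tau_g'(0+)]$. On the standard carpet this interval is non-degenerate.
\end{cor}

\begin{proof}
By \eqref{e-up} and \eqref{e-low}, $\widetilde E_h(2\beta+d_f-d_w)=E_h(\beta)$. We next compare the sums defining $\tau_h$ and $\zeta_h$. By \eqref{e-ball}, each ball $B(x,2r)$ with $x\in K_v$ lies in a set $N(vw)$ of diameter comparable to $r$. Each such set is used by a bounded number of balls from a disjoint family. Conversely, for a suitable level $n$ with $L^{-n}$ comparable to $r$, each set $N(vw)$ with $|w|=n$ lies in a ball $B(x_w,r/A)$ with $x_w\in K_{vw}$. The balls $B(x_w,r)$ split into a bounded number of disjoint families. Hence \eqref{e-up} and \eqref{e-low} give
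$$
\tau_h(q)=\zeta_h(2q)+q(d_f-d_w).
$$
The corollary now follows from Theorems \ref{thm-1}--\ref{thm-3}.
\end{proof}

Two questions remain.
\begin{itemize}
\item[(i)] Does \eqref{e-mf} hold on all of $[\zeta_h'(+\infty),\zeta_h'(0+)]$ for every harmonic function $h$? By the proof of Theorem \ref{thm-op}, it would be enough to show that all vectors of $H$ outside $H^0$ have the same scaling function.
\item[(ii)] What is $\dim_HE_h(\beta)$ for $\beta>\zeta_h'(0+)$?
\end{itemize}

\end{document}
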